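\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\P{{\mathbb P}} \def\F{{\mathbb F}}
\def\Gm{{\mathbb G}_m} \def\Qb{\overline{\Q}}
\def\cA{{\mathcal A}} \def\cC{{\mathcal C}} \def\cI{{\mathcal I}}
\def\cL{{\mathcal L}} \def\cO{{\mathcal O}} \def\cV{{\mathcal V}}
\def\e{\varepsilon}
\def\poly{\operatorname{poly}} \def\Lie{\operatorname{Lie}}
\def\End{\operatorname{End}} \def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}} \def\Sp{\operatorname{Sp}}
\def\codim{\operatorname{codim}}
\def\norm#1{\lVert #1\rVert}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title{Isogenous fibres in pencils of abelian varieties}
\author{Claude}
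\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $A,B$ be non-isogenous semistable abelian varieties over
  $\Qb(t)$ of dimension $g\ge2$ with Zariski dense symplectic
  monodromy, for instance the Jacobians of two Lefschetz pencils of
  plane curves. We prove that $A_s$ is isogenous to $B_s$ for only
  finitely many $s\in\Qb$. This gives the Zilber--Pink conjecture for
  the intersections of these curves with the Hecke correspondences in
  $\cA_g\times\cA_g$, with no asymmetry assumption and no condition on
  the position of the singular fibres.

  The main step is a bound for the height of $s$, polynomial in its
  degree, when one family degenerates at a point where the other does
  not. It needs no assumption on monodromy, and holds over any base
  curve on which the Hodge bundles split. We show that one coordinate
  of the isogeny has very small height, and compare it with periods
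  using a lower bound for linear forms that is valid at all places.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Point counting converts polynomial lower bounds for Galois orbits into
finiteness theorems. Binyamini \cite{Bin} showed that on leaves of
foliations the counting can be made effective and polynomial, and that
in several settings it also yields the Galois bounds once a height
bound is known. For the Zilber--Pink conjecture the height bound is
the principal missing ingredient. In this paper we prove one for the
points where two families of abelian varieties become isogenous.

The results are stated in~\secref{sec:results}. The main height bound
(Theorem~\ref{thm:distinct}) is proved
in~\secref{sec:small}--\secref{sec:distinct-proof}, and a
complementary bound (Theorem~\ref{thm:common})
in~\secref{sec:common-proof}. The finiteness theorem is deduced
in~\secref{sec:finite-proof}.

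\subsection{Setup}

\subsubsection{The families}

Let $C$ be a smooth projective geometrically connected curve over a
number field $k\subset\Qb\subset\C$. Let $A,B$ be semi-abelian schemes
over $C$ of relative dimension $g$, which are polarized abelian schemes
over a dense open set $U\subset C$. Write $\Sigma_A$ for the finite set
of points where $A$ is not abelian, and similarly $\Sigma_B$. We study
\begin{equation}
  \cI:=\{s\in U(\Qb): A_s\text{ is isogenous to }B_s\text{ over }\Qb\}.
\end{equation}
For a homomorphism $\phi$ of polarized abelian varieties we set
$\norm\phi^2:=\operatorname{Tr}(\phi^\dagger\phi)$, where $\dagger$ is
the adjoint for the polarizations and the trace is taken on $H_1$.

\subsubsection{Split pairs}

We call $(A,B)$ \emph{split} if there is a line bundle $M$ of positive
degree on $C$ and integers $a_i,b_j$ such that
\begin{equation}\label{eq:split}
  \Lie A\simeq\bigoplus_{i=1}^g M^{-a_i},\qquad
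  \Lie B\simeq\bigoplus_{j=1}^g M^{-b_j}.
\end{equation}
By Grothendieck's splitting theorem, \emph{every pair over $\P^1$ is
  split}. There are also examples of higher genus. If $C\subset\P^m$
parametrizes nodal members of two linear systems of plane curves of
the same degree, then by adjunction both Jacobians have Lie algebra
$\cO(-1)^{\oplus g}$.

\subsubsection{Monodromy}

Let $V_A$ be the first integral homology of a fibre of $A$, and $G_A$
the identity component of the Zariski closure of the monodromy group.
We call $A$ \emph{simple} if its geometric generic fibre is simple. We
call $A,B$ \emph{independent} if $G_{A\times B}=G_A\times G_B$.

\subsubsection{Degrees, heights and asymptotic notation}

Fix a Weil height $h_C$ attached to an ample divisor on $C$ and put
\begin{equation}
  h(s):=\max(2,h_C(s)),\qquad d(s):=\max(2,[k(s):k]).
\end{equation}
Any two choices of $h$ agree up to a bounded factor. For a place $w$ of
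a number field $K$, the absolute value $|\cdot|_w$ extends a standard
one on $\Q$, and $n_w:=[K_w:\Q_w]/[K:\Q]$. We write $X=\poly(Y)$ if
$X$ is bounded above by a polynomial in $Y$. This polynomial, and the
constants in $O(\cdot)$, depend on the fixed data but never on $s$.

\subsection{Statement of the main results}
\label{sec:results}

\begin{Thm}\label{thm:finite}
  Let $(A,B)$ be a split pair of simple, independent families with
  $g\ge2$ and $\Sigma_A\ne\emptyset$. Then $\cI$ is finite.
\end{Thm}

Over the projective line this takes the following form.

\begin{Cor}\label{cor:pencils}
  Let $A,B$ be semistable abelian varieties of dimension $g\ge2$ over
  $\Qb(t)$, each with Zariski dense monodromy in $\Sp_{2g}$. If $A$ and
  $B$ are not isogenous, then $A_s$ is isogenous to $B_s$ for only
  finitely many $s\in\Qb$.
\end{Cor}

The Jacobian of a Lefschetz pencil on a surface of irregularity zero is
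semistable and has dense monodromy \cite[Th\'eor\`eme~5.10]{Del74}.
Thus two such pencils of genus $g\ge2$ have isogenous Jacobians either
identically or at finitely many algebraic parameters.

Theorem~\ref{thm:finite} rests on two height bounds. The first is our
main technical result. It makes no assumption on monodromy or
endomorphisms.

\begin{Thm}\label{thm:distinct}
  Let $(A,B)$ be a split pair with $\Sigma_A\ne\Sigma_B$. Then for
  every $s\in\cI$ there is an isogeny $\phi:A_s\to B_s$ such that
  \begin{equation}\label{eq:main-bound}
    h(s),\ \norm\phi,\ \deg\phi=\poly(d(s)).
  \end{equation}
\end{Thm}

The remaining case of Theorem~\ref{thm:finite} is covered by a variant
of Runge's method.

\begin{Thm}\label{thm:common}
  The conclusion of Theorem~\ref{thm:distinct} also holds if $A,B$ are
  simple and independent and $\Sigma_A\cap\Sigma_B\ne\emptyset$.
\end{Thm}

\subsection{Comparison with earlier results}

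For $g\ge2$ the Hecke correspondences in $\cA_g\times\cA_g$ have
codimension at least three, so the Zilber--Pink conjecture predicts
that a Hodge generic curve meets their union in a finite set
\cite[Conjecture~1.2]{Orr}. The closest earlier result is due to Orr
\cite[Theorem~1.3]{Orr}, who extended an argument of Habegger and Pila
\cite{HP12}. He proves finiteness for the points with $\End A_s=\Z$ on
\emph{asymmetric} curves, essentially those whose two projections have
different degrees. There the height bound comes from comparing
Faltings heights. This comparison gives nothing for two pencils of
plane curves of the same degree, whose Hodge bundles are isomorphic.
Corollary~\ref{cor:pencils} needs neither asymmetry nor the
restriction on $\End A_s$.

The other approach to such height bounds is Andr\'e's $G$-function
method \cite{And89}. It requires a point of $C$ near which the isogeny
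imposes an algebraic relation on the values of $G$-functions. Daw and
Orr \cite{DO} use a point where all the families degenerate
multiplicatively. The recent proofs of the conjecture for curves in
$\cA_2$ \cite{OAI} and in $Y(1)^3$ \cite{Pap} need no boundary point,
but concern loci cut out by at least two independent classes. For
example, \cite{Pap} uses the commutator formed from two isogenies with
a common source. Here there is only one isogeny, and two general
pencils have no singular fibre in common.

Linear forms in periods were used near the boundary in work on the
Andr\'e--Oort conjecture for plane curves \cite{And98,Kuh,BMZ}. In that
setting complex multiplication supplies an algebraic number of small
height. In ours it is supplied by the splitting~\eqref{eq:split}.

We do not prove Orr's conjecture for all curves. When
$\Sigma_A\cap\Sigma_B=\emptyset$ our argument needs~\eqref{eq:split},
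and it says nothing about families with no degenerate fibre.

\subsection{Sketch of the proof}

\subsubsection{Proof of Theorem~\ref{thm:distinct}}

Let $c\in\Sigma_A\setminus\Sigma_B$ and suppose $h(s)$ is large. An
isogeny is integral at the finite places and has controlled norm at
the infinite ones. By the product formula its matrix with respect
to~\eqref{eq:split} is block triangular, and the diagonal blocks have
height $O(\log(d(s)h(s)))$. Applying it to a vector $\delta$ tangent
to the torus of $A_c$, we get a nonzero coordinate $\alpha$ of equally
small height.

Since isogenous varieties have the same places of bad reduction, $s$
can be close to $c$ only at places above a fixed finite set. At such a
place $\delta$ deforms to an analytic homomorphism $\Gm\to A_s$. Its
image in $B_s$ is close to an analytic homomorphism $\Gm\to B_c$, so
$\alpha$ is close to a period of the \emph{fixed} abelian variety
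$B_c$. Baker's method limits how close it can be. This is needed at
the finite places of bad reduction of $B_c$ as well as at infinity, so
we prove an estimate that covers both.

\subsubsection{Proof of Theorem~\ref{thm:common}}

As in \cite{EHK}, the isogeny lifts $s$ to congruence covers of $C$.
Above a common degeneration the cover of level $\ell$ has a
Galois-stable set of \emph{isotropic} cusps, of small positive
density. The height of $s$ is shared evenly among all cusps, while
almost every finite place sees only the isotropic ones. Hence nearly
all of the height is carried by $O(d(s))$ places. The isotropy
conditions for different $\ell$ are nearly independent events, and a
probability space with $O(d(s))$ points cannot support many of these.

\section{A coordinate of small height}
\label{sec:small}

Our statements are unaffected by enlarging $k$, shrinking $U$, or
replacing $C$ by a finite cover, and we do so freely. By Gabber's lemma
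\cite{Del85} we may therefore assume that $A,B$ extend to semi-abelian
schemes over a proper normal model $\cC$ of $C$ over $\cO_k$. For
$s\in\cI$ we abbreviate $h=h(s)$ and $d=d(s)$.

\subsection{Choosing the isogeny}

We use the endomorphism estimate of Masser and W\"ustholz \cite{MW};
see \cite{GR} for explicit dependence on the field. For abelian
varieties of fixed dimension with a polarization of fixed degree, it
states that the endomorphism ring is spanned by elements whose norms
are polynomial in the Faltings height and the degree of the field of
definition.

\begin{Lem}\label{lem:isogeny}
  For $s\in\cI$ there is a field $K\supset k(s)$ with $[K:\Q]=O(d)$ and
  there are isogenies $\phi:A_s\to B_s$ and $\phi':B_s\to A_s$ over $K$
  with $\norm\phi,\norm{\phi'},\deg\phi=\poly(d,h)$.
\end{Lem}
\begin{proof}
  All endomorphisms of $A_s\times B_s$ are defined over an extension of
  $k(s)$ of bounded degree, and its Faltings height is $O(h)$. Hence
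  $\Hom(A_s,B_s)$ has $O(1)$ generators of norm $\poly(d,h)$. The degree
  is a nonzero polynomial function of degree $2g$ on this group, so it
  is nonzero on some combination of the generators with coefficients
  in $\{0,\dots,2g\}$. Finally $\deg\phi=O(\norm\phi^{2g})$. The same
  argument gives $\phi'$.
\end{proof}

We keep this choice of $K,\phi,\phi'$ throughout. To
prove~\eqref{eq:main-bound} it now suffices to show
\begin{equation}\label{eq:goal}
  h=\poly(d,\log h).
\end{equation}

\subsection{The matrix of the isogeny}

Assume that $(A,B)$ is split and fix $c\in\Sigma_A$, which we may take
to be $k$-rational. Choose a rational section $m$ of $M$, regular and
nonvanishing on $U\cup\{c\}$, and an adelic metric on $M$ induced by a
model at the finite places. The sections $m^{-a_i}$ and $m^{-b_j}$ are
frames of $\Lie A$ and $\Lie B$, and we identify tangent vectors with
their coordinates in these frames. Let $\Phi=(\Phi_{ji})\in\GL_g(K)$ be
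the matrix of $\Lie\phi$.

Fix a nontrivial homomorphism $\Gm\to A_c$ over $k$, and let
$\delta\in k^g\setminus\{0\}$ be the image of $z\partial_z$ under its
differential.

\begin{Lem}\label{lem:norms}
  There are numbers $\kappa_w\ge1$, indexed by the places of $K$, with
  \begin{equation}\label{eq:entries}
    |\Phi_{ji}|_w\le\kappa_w\norm{m(s)}_w^{b_j-a_i},\qquad
    \sum_w n_w\log\kappa_w=O(\log(dh)).
  \end{equation}
\end{Lem}
\begin{proof}
  Equip the bundles~\eqref{eq:split} with the maximum norms induced by
  $M$. We must bound the operator norm of $\Lie\phi$.

  At a finite place, $\phi$ extends to the semi-abelian models obtained
  by pulling back from $\cC$ \cite[I.2.7]{FC}. So $\Lie\phi$ has norm
  at most one for the norms defined by the Lie algebras over $\cC$. Two
  models of a vector bundle define norms that agree at almost all
  places of $k$ and are uniformly equivalent at the others. The finite
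  places therefore contribute $O(1)$.

  At an infinite place, $\Lie\phi$ has norm at most $\norm\phi$ for the
  Hermitian metrics of the polarizations. Near a point of
  $C\setminus U$ with local parameter $t$, these metrics and ours are
  related by
  \begin{equation}\label{eq:hodge-norm}
    \norm\cdot_{\rm pol}=O(\norm\cdot),\qquad
    \norm\cdot=O\big((\log|1/t|)^{1/2}\,\norm\cdot_{\rm pol}\big).
  \end{equation}
  Indeed, in a suitable local frame the Gram matrix is the inverse of
  the imaginary part of the period matrix. We may thus take
  $\kappa_w=O(\norm\phi\Lambda_w)$, where $\Lambda_w\ge1$ is one plus a
  nonnegative local height of $s$ with respect to $C\setminus U$. We
  have $\sum_{w|\infty}n_w\Lambda_w=O(h)$, and the claim follows from
  the concavity of the logarithm and Lemma~\ref{lem:isogeny}.
\end{proof}

\begin{Prop}\label{prop:alpha}
  Either $h=O(\log(dh))$, or some coordinate $\alpha=(\Phi\delta)_j$ is
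  nonzero and has height $O(\log(dh))$.
\end{Prop}
\begin{proof}
  The sum $-\sum_w n_w\log\norm{m(s)}_w$ is a height of $s$ for the
  ample bundle $M$. If $\Phi_{ji}\ne0$ for some $b_j>a_i$, then
  \eqref{eq:entries} and the product formula give the first
  alternative. We may therefore assume that for every integer $a$,
  \begin{equation}\label{eq:filtration}
    \Phi\Big(\bigoplus_{a_i\le a}M_s^{-a_i}\Big)\subset
    \bigoplus_{b_j\le a}M_s^{-b_j}.
  \end{equation}
  We may assume the same for $\phi'$ in the opposite direction. Both
  maps are injective, so the two filtrations have the same dimensions
  and~\eqref{eq:filtration} is an equality. Hence each diagonal block
  $(\Phi_{ji})_{a_i=b_j=a}$ is invertible. By~\eqref{eq:entries} its
  entries have height $O(\log(dh))$.

  Take $a=\max\{a_i:\delta_i\ne0\}$. For $b_j=a$ we have
  $(\Phi\delta)_j=\sum_{a_i=a}\Phi_{ji}\delta_i$. These numbers have
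  height $O(\log(dh))$, and one of them is nonzero because the block is
  invertible.
\end{proof}

\section{Linear forms in toric periods}
\label{sec:linear-forms}

In this section $v$ is any place of $k$. We fix an embedding of $\Qb$
into $\C_v$, the completion of an algebraic closure of $k_v$. Let $Y$ be
an abelian variety of dimension $n$ over $k$, with a basis
$\partial_1,\dots,\partial_n$ of $\Lie Y$. Let $\tau:\Gm\to Y$ be a
complex or rigid analytic homomorphism over $\C_v$, and write
$d\tau(z\partial_z)=\sum u_i\partial_i$. For $v$ infinite this just
means that $2\pi iu$ is a period of $Y$.

\begin{Prop}\label{prop:baker}
  Let $d,H\ge2$ and let $\beta\in\Qb^n$ satisfy $[k(\beta):k]\le d$
  and $h(\beta)\le H$. Then
  \begin{equation}
    -\log|\beta\cdot u-1|_v=\poly(d,H).
  \end{equation}
  In particular $\beta\cdot u\ne1$.
\end{Prop}

For infinite $v$ this is a case of the results of Philippon and
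Waldschmidt \cite{PW}. We follow their method, including the choice of
parameters by means of an extremal subgroup. The use of
non-archimedean uniformizations in transcendence proofs goes back to
Bertrand \cite{Ber}.

\subsection{Growth of the uniformization}

Embed $Y$ in projective space by a symmetric, projectively normal line
bundle $\cL$, with coordinates $x=(x_0,\dots,x_\nu)$ and $x_0(0)\ne0$.

\begin{Lem}\label{lem:growth}
  The map $\tau$ is given by a tuple $\theta$ of analytic functions on
  $\Gm$, without common zeros, such that
  $\log\norm{\theta(z)}\le O(1+\log^2|z|)$.
\end{Lem}
\begin{proof}
  For $v$ infinite, restrict the theta functions of $\cL$ to the line
  $y\mapsto2\pi iyu$. They are bounded by $e^{O(1+|y|^2)}$, and become
  $1$-periodic after multiplication by the exponential of a quadratic
  polynomial in $y$. Now put $z=e^{2\pi iy}$.

  For $v$ finite, every divisor on the analytic $\Gm$ is the divisor of
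  a Weierstrass product, and every unit is a monomial. So $\theta$
  exists, and the duplication formula reads
  $\theta(z^2)=az^bf(\theta(z))$ with $f$ a tuple of quartic forms. Let
  $\psi(r)$ be the supremum of $\log\norm\theta$ on
  $e^{-r}\le|z|\le e^r$. Then $\psi(2r)\le4\psi(r)+O(1+r)$, which gives
  the bound.
\end{proof}

\subsection{The auxiliary polynomial}

We may assume $n\ge1$. Put $G=\Gm\times Y$ and
$\partial_0=z\partial_z$. Let $W\subset\Lie G$ be the hyperplane spanned
by the vectors $\partial_i+\beta_i\partial_0$, and note that
$\partial_0\notin W$. The homomorphism $\gamma(z)=(z,\tau(z))$ has
tangent vector $\xi=\partial_0+\sum u_i\partial_i$, and
\begin{equation}\label{eq:eta}
  \xi+\eta\partial_0\in W\otimes\C_v,\qquad\eta:=\beta\cdot u-1.
\end{equation}

Fix $b$ so large that
$(\cL^b\boxtimes\cL^b)\otimes\mathrm{add}^*\cL^{-1}$ has no base points
on $Y\times Y$. Then the addition of $Y$ can be represented, near any
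given finite set, by a single tuple $\mathbf a(x,x')$ of forms of
bidegree $(b,b)$.

We use an integer $c_1$, a prime $p$ and an integer $c_2$. They are
chosen sufficiently large in this order, independently of $\beta$. Put
$\Xi=\gamma(\mu_p)$. This is a group of $p$ torsion points of $G$, which
we may assume to be $k$-rational. Choose $\mathbf a$ valid at
$(\tau(\zeta),0)$ for all $\zeta\in\mu_p$. Set
\begin{equation}\label{eq:parameters}
  N=2\lceil c_2dH\rceil^2,\qquad
  \mu=\min_{Y'}N^{\codim Y'}\deg Y',\qquad D=c_1\mu,\qquad T=ND.
\end{equation}
Here $Y'$ ranges over the abelian subvarieties of $Y$ with
$\Lie Y'\subset W$, and the codimension is taken in $Y$. Taking $Y'=0$
shows that $\mu\le N^n$, so $T=\poly(d,H)$.

Let $F(z,x)$ have degree at most $D$ in $z$ and be homogeneous of
degree $D$ in $x$. We use only monomials from a set that is a basis
modulo the ideal of $Y$, so that $F$ has $\gg D^{n+1}$ free
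coefficients. Let $\epsilon(y)$ be the formal power series giving the
coordinates of $\exp(\sum y_i\partial_i)$, normalized by
$\epsilon_0=1$, and expand
\begin{equation}\label{eq:Fa}
  F\big(ze^{\beta\cdot y},\mathbf a(x,\epsilon(y))\big)
  =\sum_{a\in\Z_{\ge0}^n}F_a(z,x)\,y^a.
\end{equation}
Each $F_a$ has degree at most $D$ in $z$ and degree $bD$ in $x$. The
polynomial $F$ vanishes to order $r$ along $W$ at $\sigma\in\Xi$ if and
only if $F_a(\sigma)=0$ for $|a|<r$.

The functions $x_i/x_0$ lie in a finitely generated ring of functions
regular at $0$ that is stable under the $\partial_i$. The Leibniz rule
therefore gives, for $|a|<2T$ and every place $w$ of $K:=k(\beta)$,
\begin{equation}\label{eq:Fa-size}
  \norm{F_a}_w\le e^{E_w}\norm F_w,\qquad
  \sum_wn_wE_w=O(E),\qquad E:=T(H+\log T).
\end{equation}
The norm of a polynomial is the maximum of its coefficients.

\begin{Lem}\label{lem:siegel}
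  There is a nonzero $F$ over $K$, of projective height $O(E)$, that
  vanishes to order $2T$ along $W$ at the identity.
\end{Lem}
\begin{proof}
  Let $Y'$ attain the minimum in~\eqref{eq:parameters} and put
  $r=\codim Y'$. Restrict $y$ in~\eqref{eq:Fa} to an $r$-dimensional
  complement of $\Lie Y'$ in $W$. For $F$ to vanish as required it
  suffices that the resulting coefficients of order less than $2T$
  vanish on $\{1\}\times Y'$. Hence the linear system
  $\{F_a(1,x(0))=0\}_{|a|<2T}$ has rank at most
  \begin{equation}
    (2T)^rh^0(Y',\cL^{bD})=O(N^r\deg Y'\cdot D^n)=O(D^{n+1}/c_1).
  \end{equation}
  For large $c_1$ this is at most half the number of unknowns. The
  equations have height $O(E)$. By Siegel's lemma \cite{BV} there is a
  solution of height $O(E+[K:\Q]^{-1}\log|\operatorname{disc}K|)$. The
  last term is $O(dH)$ by \cite[Theorem~2]{Sil}, and $dH\le E$.
\end{proof}

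\subsection{Extrapolation}

\begin{Lem}\label{lem:extrapolate}
  If $|\eta|\le e^{-NT}$, then $F$ vanishes to order $T$ along $W$ at
  every point of $\Xi$.
\end{Lem}
\begin{proof}
  Absolute values are taken in $\C_v$. Fix $|a|<T$ and put
  $f(z)=F_a(z,\theta(z))$. By~\eqref{eq:Fa} the function
  $F_a/x_0^{bD}$ vanishes to order $2T-|a|>T$ along $W$ at the identity.
  Thus $(\xi+\eta\partial_0)^j(F_a/x_0^{bD})$ vanishes there for $j<T$.
  Expanding in powers of $\eta$, we see that $\xi^j(F_a/x_0^{bD})$ is
  bounded at the identity by $|\eta|\norm{F_a}e^{O(T\log T)}$. Since
  $f=\theta_0^{bD}\cdot(F_a/x_0^{bD})\circ\gamma$, a bound of the same
  form holds for the coefficients of the Taylor polynomial $P$ of $f$
  at $z=1$ of degree less than $T$.

  The function $(f-P)z^{T/2}(z-1)^{-T}$ is analytic on $\Gm$. Apply the
  maximum principle on $R^{-1}\le|z|\le R$, with $R\ge2$ in the value
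  group. On both boundary circles
  $|z^{T/2}(z-1)^{-T}|\le2^TR^{-T/2}$. Using Lemma~\ref{lem:growth} we
  obtain, for $\zeta\in\mu_p$,
  \begin{equation}
    |f(\zeta)|\le\norm{F_a}\,e^{O(T\log T)}
    \big(R^{-T/2}e^{O(D\log^2R)}+|\eta|R^T\big).
  \end{equation}
  Choose $c_0N\le\log R\le2c_0N$ with $c_0$ a small constant. As
  $T=ND$, the bracket is at most $2e^{-c_0NT/4}$.

  Let $\sigma=\gamma(\zeta)$, with fixed coordinates in $k$. Then
  $F_a(\sigma)\in K$ differs from $f(\zeta)$ by a factor of absolute
  value $e^{O(D)}$. If $F_a(\sigma)\ne0$, then the product formula,
  \eqref{eq:Fa-size} and Lemma~\ref{lem:siegel} give
  \begin{equation}
    \frac{c_0NT}{4[K:\Q]}=O(E),\qquad\text{that is}\qquad
    N=O\big(d(H+\log N)\big).
  \end{equation}
  This is false for large $c_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:baker}}

Suppose that $|\eta|\le e^{-NT}$. By Lemma~\ref{lem:extrapolate}, $F$
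vanishes to order $T$ along $W$ on the group $\Xi$, and it does not
vanish identically on $G$. Philippon's zero estimate
\cite[Th\'eor\`eme~2.1]{Phi} then gives a connected algebraic subgroup
$G'\ne G$ with
\begin{equation}\label{eq:zero-estimate}
  T^r\cdot\#\big((\Xi+G')/G'\big)\cdot\deg G'\cdot D^{\dim G'}
  \le c_3D^{n+1},
\end{equation}
where $r$ is the codimension of $W\cap\Lie G'$ in $W$, and $c_3$ depends
only on $Y$ and $\cL$.

If $\Lie G'\not\subset W$, then $r=n+1-\dim G'\ge1$ and
\eqref{eq:zero-estimate} gives $N\le c_3$, which is false.

Suppose $\Lie G'\subset W$. A connected subgroup of $\Gm\times Y$ either
contains $\Gm$ or lies in $Y$. Since $\partial_0\notin W$, the group
$G'$ is one of the $Y'$ in~\eqref{eq:parameters}, of codimension $r$ in
$Y$, and $\Xi$ injects into $G/G'$. Now~\eqref{eq:zero-estimate} gives
$p\mu D^n\le c_3D^{n+1}$, that is $p\le c_1c_3$. This is false for large
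$p$.

Hence $-\log|\eta|<NT=\poly(d,H)$. \qed

\section{Proof of Theorem~\ref{thm:distinct}}
\label{sec:distinct-proof}

Exchanging $A$ and $B$ if necessary, fix
$c\in\Sigma_A\setminus\Sigma_B$. Let $t\in k(C)$ be a local parameter at
$c$. We use the notation of~\secref{sec:small}.

\subsection{The isogeny near the degenerate fibre}

\begin{Lem}\label{lem:local}
  Let $v$ be a place of $k$. There are a disc
  $\Delta_v\subset C(\C_v)$ around $c$ and analytic homomorphisms
  $\tau_1,\dots,\tau_r:\Gm\to B_c$, with tangent vectors
  $u_1,\dots,u_r$, having the following property. If $s\in\cI$ lies in
  $\Delta_v$ under a $k$-embedding $K\to\C_v$, then there are integers
  $\nu_i$, of ordinary absolute value $O(\norm\phi)$, with
  \begin{equation}\label{eq:approx}
    \Big|\Phi\delta-\sum_i\nu_iu_i\Big|_v
    =O\big(\norm\phi\cdot|t(s)|_v^{1/2}\big).
  \end{equation}
\end{Lem}
\begin{proof}
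  We construct analytic sections $\delta(\cdot)$ of $\Lie A$ and
  $u_i(\cdot)$ of $\Lie B$ near $c$, with values $\delta$ and $u_i$ at
  $c$, such that
  \begin{equation}\label{eq:exact}
    \Phi\delta(s)=\sum_i\nu_iu_i(s),\qquad\nu_i=O(\norm\phi).
  \end{equation}
  This implies~\eqref{eq:approx}, because the proof of
  Lemma~\ref{lem:norms} gives $|\Phi|_v=O(\norm\phi\log|1/t(s)|_v)$
  near $c$.

  \emph{Infinite $v$.} The relative exponential map of $A$ is a local
  biholomorphism. So the period $2\pi i\delta$ of $A_c$ extends to a
  holomorphic family of periods $2\pi i\delta(\cdot)$. As $B$ is abelian
  near $c$, its period lattices have a holomorphic basis
  $2\pi iu_1(\cdot),\dots,2\pi iu_{2g}(\cdot)$. Put
  $\tau_i(z)=\exp(u_i\log z)$. The map $\Phi$ takes periods to periods,
  which gives the equality in~\eqref{eq:exact}.
  By~\eqref{eq:hodge-norm} we have $\norm{\delta(s)}_{\rm pol}=O(1)$,
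  so $\nu_i=O(\norm\phi)$.

  \emph{Finite $v$.} Let $\cO$ be the ring of integers of a large finite
  extension of $k_v$, with uniformizer $\pi$. For large $e$, expansion
  at $c$ in the variable $x=t/\pi^e$ defines a morphism
  $\operatorname{Spec}\cO[[x]]\to\cC$. The pullback of $A$ is abelian
  outside $\pi x=0$, and that of $B$ is abelian outside $\pi=0$.

  Over the complete local ring $\cO[[x]]$ the tori of the closed fibres
  lift uniquely to the tori of the Raynaud extensions
  \cite[II.1]{FC}, and we may assume that they are split. Let $X_A,X_B$
  be their cocharacter groups. Each cocharacter has a tangent vector in
  the Lie algebra over $\cO[[x]]$, which is an analytic section on the
  disc $|x|<1$. Formal completion commutes with specialization, so at a
  point with abelian fibre these tori specialize to the tori of the
  rigid uniformization of that fibre.

  A basis of $X_B$ thus gives the sections $u_i(\cdot)$ and, at $x=0$,
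  the maps $\tau_i$. The homomorphism $\Gm\to A_c$ extends over $\cO$
  \cite[I.2.7]{FC}, and its reduction is an element $\chi\in X_A$. By
  uniqueness of lifting, the tangent vector $\delta(\cdot)$ of $\chi$
  takes the value $\delta$ at $x=0$. The isogeny induces a map
  $\phi_*:X_A\to X_B$, and the coordinates $\nu_i$ of $\phi_*\chi$
  satisfy the equality in~\eqref{eq:exact}.

  It remains to bound them. The polarization and the monodromy pairing
  of $A_s$ define a positive definite form $q_{A,s}$ on the dual of
  $X_A\otimes\R$. The monodromy pairing is the specialization of a
  pairing with values in divisors on $\operatorname{Spec}\cO[[x]]$,
  supported where $A$ is not abelian \cite[III.10]{FC}. Therefore
  \begin{equation}
    q_{A,s}=q_0+q_1\log|1/x(s)|_v
  \end{equation}
  for fixed forms $q_0,q_1$. Letting $x$ tend to zero shows that
  $q_1\ge0$. After shrinking the disc, $q_{A,s}$ is thus bounded below
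  by a fixed positive definite form, and $\chi$ has norm $O(1)$ for the
  dual form. For $B$ the term $q_1$ is absent, so $q_{B,s}$ is
  constant. With respect to these forms the adjoint of $\phi_*$ is
  $\phi^\dagger_*$, and the eigenvalues of $\phi^\dagger\phi$ are at most
  $\norm\phi^2$. Hence $\phi_*\chi$ has norm $O(\norm\phi)$ in a fixed
  Euclidean lattice.
\end{proof}

\subsection{Finishing the proof}

Let $\lambda_w(s)\ge0$ be local heights with respect to the divisor
$c$, so that $h=O(1+\sum_wn_w\lambda_w(s))$. Choose a finite set $S$ of
places of $k$, containing the infinite ones, such that outside $S$ the
variety $B_c$ has good reduction and $\lambda_w(s)>0$ forces $s$ and
$c$ to have the same reduction in $\cC$. If $\lambda_w(s)>0$ at such a
place, then $A_s$ has bad semistable reduction while $B_s$ has good
reduction. This is impossible for isogenous varieties. So
$\lambda_w(s)=0$ unless $w$ lies over $S$.

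Let $w$ lie over $v\in S$. If $s\notin\Delta_v$ then
$\lambda_w(s)=O(1)$, so assume $s\in\Delta_v$. The first alternative of
Proposition~\ref{prop:alpha} already gives~\eqref{eq:goal}, so we may
take $\alpha=(\Phi\delta)_j$ as in the second. Apply
Proposition~\ref{prop:baker} to $Y=B_c^r$, to
$\tau=(\tau_1,\dots,\tau_r)$, and to the linear form
\begin{equation}
  \beta\cdot(y_1,\dots,y_r)=\alpha^{-1}\sum_i\nu_i(y_i)_j.
\end{equation}
Its coefficients have degree $O(d)$ and height $O(\log(dh))$. Also
$-\log|\alpha|_w\le O(d\log(dh))$ by Liouville's inequality. We obtain
\begin{equation}
  -\log\Big|\alpha-\sum_i\nu_i(u_i)_j\Big|_w=\poly(d,\log h).
\end{equation}
Comparison with~\eqref{eq:approx} gives
$\lambda_w(s)=\log|1/t(s)|_w+O(1)=\poly(d,\log h)$. The weights $n_w$
of the places over $S$ add up to $\#S$, and~\eqref{eq:goal} follows.
\qed

\section{Proof of Theorem~\ref{thm:common}}
\label{sec:common-proof}

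We combine Runge's method on congruence covers (compare \cite{BP}) with
the isotropy of toric parts, which is also the source of the relations
at finite places in \cite{DO}.

\subsection{The monodromy groups}

Let $\Gamma$ be the monodromy group of $A\times B$, and $\Gamma_m$ its
image modulo $m$. The group $G=G_A\times G_B$ is semisimple
\cite[\S4.2]{Del71}. By strong approximation \cite{MVW,Nor}, after
passing to a finite cover of $C$ we have $\Gamma\subset G(\Q)$ and, for
all large primes $\ell\ne\ell'$,
\begin{equation}\label{eq:strong}
  \Gamma_\ell=G_A(\F_\ell)^+\times G_B(\F_\ell)^+,\qquad
  \Gamma_{\ell\ell'}=\Gamma_\ell\times\Gamma_{\ell'}.
\end{equation}
Here $+$ denotes the subgroup generated by unipotent elements, which
has bounded index.

Fix $c\in\Sigma_A\cap\Sigma_B$ and a function $t\in k(C)$ with a simple
zero at $c$. We may assume that the tori $T_A\subset A_c$ and
$T_B\subset B_c$ are split over $k$. Their torsion points lift uniquely
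over $\Qb[[t]]$. We regard $T_A[\ell]$ as a subgroup of
$A[\ell]=V_A/\ell$ over the field of Puiseux series at $c$, and likewise
for $B$. The Weil pairing on $B[\ell]$ is written additively as
$\langle\cdot,\cdot\rangle$.

\begin{Lem}\label{lem:density}
  Let $\ell$ be a large prime and $\psi:V_A/\ell\to V_B/\ell$ an
  isomorphism. There are $\delta_A\in T_A[\ell]$ and
  $\delta_B\in T_B[\ell]$ such that the proportion $p_\ell$ of
  $(\gamma_A,\gamma_B)\in\Gamma_\ell$ with
  $\langle\psi\gamma_A\delta_A,\gamma_B\delta_B\rangle=0$ satisfies
  \begin{equation}
    \ell^{-8g^2}\le p_\ell=O(1/\ell).
  \end{equation}
\end{Lem}
\begin{proof}
  The algebra generated by $\Gamma$ in $\End(V_A\otimes\Q)$ is
  semisimple, and its centre consists of Hodge endomorphisms
  \cite[\S4.2]{Del71}. Since $A$ is simple, this algebra is simple. The
  local monodromy at $c$ is $1+N$ with $N\ne0$, $N^2=0$ and
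  $NV_A\subset H_1(T_A,\Z)$. Hence there is an identity
  \begin{equation}\label{eq:ideal}
    \sum_i\pm\gamma_iN\gamma_i'=\nu\cdot\mathrm{id},\qquad
    \gamma_i,\gamma_i'\in\Gamma,\quad\nu\in\Z\setminus\{0\}.
  \end{equation}
  For large $\ell$ the translates of $T_A[\ell]$ therefore span
  $V_A/\ell$, and the same holds for $B$. So we can choose
  $\delta_A,\delta_B$ for which the pairing in the statement does not
  vanish identically. It is a polynomial of bounded degree on the
  connected group $G$, and the Lang--Weil estimates give
  $p_\ell=O(1/\ell)$.

  Choose $\gamma_B$, and $x$ in the orbit of $\delta_A$, such that the
  linear form $f=\langle\psi(\cdot),\gamma_B\delta_B\rangle$ is nonzero
  at $x$. By~\eqref{eq:ideal} we have $f(\gamma_iN\gamma_i'x)\ne0$ for
  some $i$. Then $j\mapsto f(\gamma_i(1+N)^j\gamma_i'x)$ is a nonconstant
  affine function on $\F_\ell$, so it has a zero.
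  By~\eqref{eq:strong} we get $p_\ell\ge1/\#\Gamma_\ell$.
\end{proof}

\subsection{Sharing the height among the cusps}

Let $X_m\to U$ be the finite \'etale cover parametrizing a basis of
$A[m]$ together with a basis of $B[m]$. By repeated doubling and
addition, multiplication by $m$ is given on $\poly(m)$ charts by forms
of degree and logarithmic height $\poly(m)$. By the arithmetic B\'ezout
theorem, $X_m$ has degree and height $\poly(m)$ in a fixed projective
space. Take a ratio of linear forms, with integer coefficients of size
$\poly(m)$, that separates the generic fibre of $t:X_m\to\P^1$, and
multiply it by its denominator in $k[t]$. We obtain a function $z$,
integral over $k[t]$, whose characteristic polynomial $F_m(t,z)$ is
squarefree of degree and height $\poly(m)$. If $h$ exceeds a suitable
polynomial in $m$, then $t(s)$ is finite, nonzero, and not a root of
the discriminant of $F_m$. We assume this.

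Call the Puiseux roots $\sum_ia_it^{i/e}$ of $F_m$ at $t=0$
\emph{branches}; here $e=O(m)$. The quantitative Eisenstein theorem
\cite{BB} gives numbers $R_v\ge1$, indexed by the places of $k$, with
$\sum n_v\log R_v=\poly(m)$, such that $|a_i|_w\le R_v^{i+1}$ for all
branches and all $w$ over $v$. Put
\begin{equation}
  \lambda_w:=\log^+|1/t(s)|_w,\qquad
  h_t:=\sum_wn_w\lambda_w,
\end{equation}
so that $h_t$ is the height of $t(s)$. Call $w$ \emph{$m$-close} if
$\lambda_w>e\log R_v$, with $2R_v$ in place of $R_v$ for infinite $v$.
The other places contribute $\poly(m)$ to $h_t$.

Let $y\in X_m(\Qb)$ lie over $s$. Work in a number field containing the
coordinates of $y$, the $e$-th roots of $t(s)$ and all the $a_i$. At an
$m$-close place all branches converge, and $z(y)$ is the value of exactly
one of them, once a root $t(s)^{1/e}$ is fixed. We say that $y$
\emph{lies on} that branch at $w$. This notion is compatible with
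changes of basis and with the maps $X_{mm'}\to X_m$. Indeed, any
function integral over $k[t]$ is a polynomial in $t,z$ divided by the
discriminant.

The next lemma is a quantitative form of Weil's decomposition theorem,
in the manner of Bombieri \cite{Bom}. We prove it because we need
polynomial dependence on $m$.

\begin{Lem}\label{lem:weil}
  Let $Y$ be the smooth completion of the geometric component of $X_m$
  through $y$, and $n$ the degree of $t$ on $Y$. Let $P\in Y$ be a zero
  of $t$ of order $e_P$, and let $h_P$ be the sum of $n_w\lambda_w$ over
  the $m$-close places where $y$ lies on a branch centred at $P$. For
  $0<\e<1$, either $h=\poly(m,1/\e)$ or
  \begin{equation}
    \Big|h_P-\frac{e_P}nh_t\Big|\le\e h_t.
  \end{equation}
\end{Lem}
\begin{proof}
  Let $F$ be the irreducible factor of $F_m$ over $\Qb$ that defines
  $Y$. Its degree and height are at most some $Q=\poly(m)$. For an
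  integer $L\ge1$, choose a nonzero polynomial $f(t,z)$ with
  $\deg_tf<L$ and $\deg_zf<n$ that vanishes to order $nL-1$ at $P$. By
  Cramer's rule and Eisenstein's theorem we can take $f$ of height
  $\poly(L,m)$. As a function on $Y$, $f$ is nonzero and has at most
  $n(L-1)+nQ$ poles. Its order $j$ at $y$ is therefore at most $Q^2$.

  The function $f_1=(\partial_zF)^{2j}(d/dt)^jf$ is nonzero at $y$ and
  vanishes to order at least $nL-1-je_P$ at $P$. It is a polynomial in
  $t,z$ of height $\poly(L,m)$, of degree at most $L+\poly(m)$ in $t$ and
  of degree $\poly(m)$ in $z$. Apply the product formula to $f_1(y)$.
  Use its Puiseux expansion at the places counted by $h_P$, and
  elsewhere bound $z(y)$ by means of the monic equation $F=0$. We get
  \begin{equation}
    \Big(\frac{nL}{e_P}-\poly(m)\Big)h_P
    \le(L+\poly(m))h_t+\poly(L,m).
  \end{equation}
  Take $L=\poly(m)/\e$ sufficiently large. Unless
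  $h=\poly(m,1/\e)$, this gives $h_P\le(e_P/n+\e/2n)h_t$ for every $P$.
  The lower bound follows from $\sum_Pe_P=n$ and
  $\sum_Ph_P\ge h_t-\poly(m)$.
\end{proof}

\subsection{Isotropic branches}

Choose compatible points $y_m\in X_m(\Qb)$ over $s$. A branch $b$ of
$X_m$ above $c$ is a pair of bases over the field of Puiseux series.
Let $\psi_b:A[m]\to B[m]$ be the map whose matrix in the bases $b$ equals
the matrix of $\phi$ in the bases $y_m$. The branches above $c$ on the
component through $y_m$ form a $\Gamma_m$-torsor.

Let $\ell\nmid\deg\phi$ be a large prime. Apply Lemma~\ref{lem:density}
to $\psi_b$ for one branch $b$ of the component through $y_\ell$, and
keep the resulting $\delta_A,\delta_B$. For $\ell\mid m$, call a branch
$b$ of $X_m$ above $c$ \emph{$\ell$-isotropic} if
$\langle\psi_b\delta_A,\delta_B\rangle=0$. On the component through
$y_\ell$ these branches have proportion $p_\ell$.
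By~\eqref{eq:strong}, on the component through $y_{\ell\ell'}$ the
branches that are both $\ell$- and $\ell'$-isotropic have proportion
$p_\ell p_{\ell'}$.

\begin{Lem}\label{lem:isotropic}
  Let $w$ be an $\ell$-close place at which $y_\ell$ lies on a branch
  $b$ above $c$.
  \begin{enumerate}
  \item Whether $b$ is $\ell$-isotropic depends only on the restriction
    of $w$ to $K$.
  \item There is a finite set $S$ of places of $k$, independent of $s$
    and $\ell$, such that $b$ is $\ell$-isotropic whenever
    $w\nmid\ell$ does not lie over $S$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  (1) The tori are split, so the cyclic groups generated by $\delta_A$
  and $\delta_B$ are defined over $k((t))$. Hence isotropy is invariant
  under the Galois group of $k((t))$. Let
  $\sigma\in\operatorname{Gal}(\Qb/K)$. At the conjugate place
  $\sigma w$ the point $\sigma y_\ell$ lies on $\sigma b$. Since $\phi$
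  is defined over $K$, we have $\sigma y_\ell=y_\ell\gamma$ for a change
  of bases $\gamma$ that preserves the matrix of $\phi$. So at
  $\sigma w$ the point $y_\ell$ lies on $(\sigma b)\gamma^{-1}$, and
  $\psi_{(\sigma b)\gamma^{-1}}=\psi_{\sigma b}$.

  (2) Let $v$ be the place of $k$ under $w$, and $\cO$ the completed ring
  of integers of the maximal unramified extension of $k_v$. Choose $S$
  so that for $v\notin S$ the residue disc of $c$ is given by
  $\cO[[t]]$, the tori $T_A,T_B$ extend over $\cO$, and $A,B$ are
  abelian over $\cO[[t]][1/t]$. The local monodromy is unipotent, so by
  Abhyankar's lemma $X_\ell$ splits over $\cO[[t^{1/\ell}]][1/t]$. The
  branch $b$ is the section that specializes to $y_\ell$.

  The Weil pairing is constant along this section, so it may be
  computed at $s$. There $\delta_A,\delta_B$ specialize into the toric
  parts of $A_s[\ell]$ and $B_s[\ell]$ at $w$, and $\psi_b$ specializes
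  to $\phi$. A homomorphism preserves toric parts, and the toric part is
  isotropic by Grothendieck's orthogonality theorem
  \cite[IX.2.4]{SGA}.
\end{proof}

\subsection{Finishing the proof}

Let $J-1=O(d)$ be the number of places of $K$ over $S$. The integer
$\deg\phi$ has $O(\log(dh))$ prime factors. We can therefore choose
large primes $\ell_1,\dots,\ell_J$ not dividing it, all at most some
$\Lambda_0=\poly(d,\log h)$. Put $\Lambda=c_4J\Lambda_0^{8g^2}$ with
$c_4$ a large constant. Enlarging $\Lambda_0$ if necessary, choose two
more primes $\ell_{J+1},\ell_{J+2}$ in $[\Lambda,2\Lambda]$ not dividing
$\deg\phi$. We assume that $h$ exceeds a sufficiently large polynomial
in $\Lambda$ and derive a contradiction. This will
prove~\eqref{eq:goal}.

Let $\cV$ be the set of places of $K$ that are $m$-close for every $m$ of
the form $\ell_i$ or $\ell_i\ell_j$, and at which the points $y_m$ lie
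on branches above $c$. Give $w\in\cV$ the mass
$\rho(w)=n_w\lambda_w\deg(t)/h_t$, where $\deg(t)$ is the degree of $t$
on $C$. Let $E_i\subset\cV$ be the set where the branch is
$\ell_i$-isotropic; it is well defined by
Lemma~\ref{lem:isotropic}(1). Write $p_i=p_{\ell_i}$. Summing
Lemma~\ref{lem:weil} over the relevant points $P$ gives, for $i\ne j$,
\begin{equation}\label{eq:moments}
  \rho(\cV)=1+O(\Lambda^{-1}),\quad
  \rho(E_i)=p_i+O(\Lambda^{-1}),\quad
  \rho(E_i\cap E_j)=p_ip_j+O(\Lambda^{-1}).
\end{equation}

Let $\cV_S\subset\cV$ consist of the places over $S$. By
Lemma~\ref{lem:isotropic}(2) we have
$\cV\setminus\cV_S\subset E_{J+1}\cup E_{J+2}$, and this set has mass
$O(\Lambda^{-1})$ by Lemma~\ref{lem:density}. So~\eqref{eq:moments}
remains true when $\rho$ is restricted to $\cV_S$. Consider
\begin{equation}
  f_i=\frac{\mathbf 1_{E_i}-p_i}{\sqrt{p_i(1-p_i)}}
  \in L^2(\cV_S,\rho),\qquad i=1,\dots,J.
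\end{equation}
Since $\Lambda_0^{-8g^2}\le p_i\le1/2$, each entry of their Gram matrix
differs from that of the identity matrix by
$O(\Lambda_0^{8g^2}/\Lambda)=O(1/(c_4J))$. For large $c_4$ the $f_i$ are
therefore linearly independent. This is impossible because
$\#\cV_S<J$. \qed

\section{Proof of Theorem~\ref{thm:finite}}
\label{sec:finite-proof}

Since $\Sigma_A\ne\emptyset$, either $\Sigma_A\ne\Sigma_B$ or
$\Sigma_A\cap\Sigma_B\ne\emptyset$. So~\eqref{eq:main-bound} holds for
all $s\in\cI$. Suppose that $\cI$ is infinite. By Northcott's theorem
$d(s)$ is then unbounded on $\cI$. We now follow the Pila--Zannier
strategy, as in \cite{HP12,Orr}. We may assume that the monodromy group
lies in $G_A\times G_B$.

\subsection{Counting}

Cover $U(\C)$ by finitely many simply connected semialgebraic open sets
$\Delta$, taking sectors near the punctures, and trivialize the integral
homology of $A$ and $B$ on each. The Hodge filtrations define
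holomorphic maps $F_A,F_B$ from $\Delta$ to the Grassmannian of
$g$-planes in $\C^{2g}$. They are definable in $\R_{\rm an,exp}$
\cite{BKT}, and so is
\begin{equation}
  Z_\Delta=\{(\psi,s)\in\GL_{2g}(\R)\times\Delta:
  \psi F_A(s)=F_B(s)\}.
\end{equation}

Each conjugate of $(s,\phi)$ over $k$ gives a point of some $Z_\Delta$
with $\psi$ integral. The Hodge norms of the chosen bases and of their
duals grow at most logarithmically at the punctures, so at a conjugate
of $s$ they are $\poly(d,h)$. Conjugation preserves $\norm\phi$. Thus
by~\eqref{eq:main-bound} the entries of $\psi$ are at most $\poly(d)$ in
absolute value.

For some $\Delta$ and arbitrarily large $d$, we get $\gg d$ points of
$Z_\Delta$ with distinct second coordinates and with integral first
coordinates of size $\poly(d)$. We apply the semi-rational counting
theorem \cite[Corollary~7.2]{HP16}. It states that if the points of a
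definable set whose first coordinate is rational of height at most $T$
have more than $c(\e)T^\e$ distinct second coordinates, then the set
contains a continuous path with semialgebraic first coordinate and
nonconstant second coordinate. Let $(\psi(r),s(r))$, $r\in[0,1]$, be
such a path in $Z_\Delta$. The Zariski closure
$\Psi\subset\GL_{2g}(\C)$ of $\{\psi(r)\}$ has dimension at most one.

Let $Y$ be the Zariski closure of the image of $(F_A,F_B)$ on the
universal cover of $U(\C)$, and $Y_B$ its second projection. The set
$\{s(r)\}$ is infinite and compact, so by analytic continuation $Y$ lies
in the closure of
\begin{equation}
  \{(\psi^{-1}F,F):\psi\in\Psi,\ F\in Y_B\}.
\end{equation}
Hence the general fibre of $Y\to Y_B$ has dimension at most one. On the
other hand $Y$ is irreducible and invariant under monodromy, so by
independence it is invariant under $G_A\times\{1\}$. It follows that
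\begin{equation}\label{eq:orbit}
  \dim G_A(\C)\cdot F_A(s)\le1\qquad\text{for all }s.
\end{equation}

\subsection{Finishing the proof}

We show that~\eqref{eq:orbit} forces $g=1$. At a very general point the
Mumford--Tate group normalizes $G_A$ \cite{And92}. So
$\mathfrak g=\Lie G_A$ is a semisimple Lie algebra with a Hodge
structure of type $(-1,1),(0,0),(1,-1)$, and~\eqref{eq:orbit} says that
$\dim\mathfrak g^{-1,1}\le1$. A simple ideal of $\mathfrak g_\R$ of type
$(0,0)$ is compact, so at most one simple ideal is noncompact.

No nonzero rational ideal is compact, since the monodromy group is
integral and Zariski dense. Hence $\mathfrak g$ is simple over $\Q$.
The monodromy at a point of $\Sigma_A$ gives a nonzero
$N\in\mathfrak g$ with $N^2=0$. It has a nonzero nilpotent component in
every simple ideal of $\mathfrak g_\R$, so none of these is compact.
Thus $\mathfrak g_\C$ is simple and $\dim\mathfrak g^{-1,1}=1$, which
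gives $\mathfrak g_\C=\mathfrak{sl}_2$. As $N$ is rational,
$\mathfrak g=\mathfrak{sl}_2(\Q)$.

The invariants of $\mathfrak g$ in $V_A\otimes\Q$ form a Hodge
substructure, which is zero because $A$ is simple. Since $N^2=0$, we get
$V_A\otimes\Q=\Q^2\otimes V'$ with trivial action on $V'$. The operator
defining the Hodge grading normalizes $\mathfrak g$, so it has the form
$X_1\otimes1+1\otimes X_2$ with $X_1$ non-scalar. It has only two
eigenvalues, so $X_2$ is scalar. Hence $\End V'$ consists of Hodge
endomorphisms commuting with monodromy. Simplicity of $A$ now gives
$\dim V'=1$, that is $g=1$. This contradiction proves
Theorem~\ref{thm:finite}. \qed

\subsection{Proof of Corollary~\ref{cor:pencils}}

The connected N\'eron models of $A$ and $B$ are semi-abelian schemes over
$\P^1$, defined over a number field, and they form a split pair. Both
are simple, since $\Sp_{2g}$ acts irreducibly. The monodromy is generated
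by the local monodromies, which are unipotent. So $\Sigma_A\ne\emptyset$,
and the Zariski closure of the monodromy group of $A\times B$ is
connected.

Suppose that this closure is not $\Sp_{2g}\times\Sp_{2g}$. By Goursat's
lemma its Lie algebra is the graph of an automorphism of
$\mathfrak{sp}_{2g}$, and all such automorphisms are inner. The
monodromy invariants in $\Hom(V_A,V_B)\otimes\Q$ then form a line spanned
by an isomorphism. By the theorem of the fixed part \cite{Del71} this
line is a Hodge structure, necessarily of type $(0,0)$, so $A$ and $B$
are isogenous. This is excluded. Hence $A,B$ are independent and
Theorem~\ref{thm:finite} applies. \qed

\begin{thebibliography}{99}

\bibitem{And89} Y.~Andr\'e, \emph{$G$-functions and geometry}, Vieweg,
  1989.

\bibitem{And92} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge
  structures and the theorem of the fixed part, \emph{Compositio Math.}
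  82 (1992).

\bibitem{And98} Y.~Andr\'e, Finitude des couples d'invariants modulaires
  singuliers sur une courbe alg\'ebrique plane non modulaire,
  \emph{J. Reine Angew. Math.} 505 (1998).

\bibitem{BKT} B.~Bakker, B.~Klingler and J.~Tsimerman, Tame topology of
  arithmetic quotients and algebraicity of Hodge loci,
  \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{Ber} D.~Bertrand, S\'eries d'Eisenstein et transcendance,
  \emph{Bull. Soc. Math. France} 104 (1976).

\bibitem{BB} Yu.~Bilu and A.~Borichev, Remarks on Eisenstein's theorem,
  \emph{J. Aust. Math. Soc.} 94 (2013).

\bibitem{BMZ} Yu.~Bilu, D.~Masser and U.~Zannier, An effective ``theorem
  of Andr\'e'' for CM-points on a plane curve,
  \emph{Math. Proc. Cambridge Philos. Soc.} 154 (2013).

\bibitem{BP} Yu.~Bilu and P.~Parent, Serre's uniformity problem in the
  split Cartan case, \emph{Ann. of Math.} 173 (2011).

\bibitem{Bin} G.~Binyamini, Point counting for foliations over number
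  fields, \emph{Forum Math. Pi} 10 (2022).

\bibitem{Bom} E.~Bombieri, On Weil's ``th\'eor\`eme de
  d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983).

\bibitem{BV} E.~Bombieri and J.~Vaaler, On Siegel's lemma,
  \emph{Invent. Math.} 73 (1983).

\bibitem{DO} C.~Daw and M.~Orr, The large Galois orbits conjecture under
  multiplicative degeneration, arXiv:2306.13463.

\bibitem{Del71} P.~Deligne, Th\'eorie de Hodge II,
  \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{Del74} P.~Deligne, La conjecture de Weil I,
  \emph{Publ. Math. IH\'ES} 43 (1974).

\bibitem{Del85} P.~Deligne, Le lemme de Gabber, \emph{Ast\'erisque} 127
  (1985).

\bibitem{EHK} J.~Ellenberg, C.~Hall and E.~Kowalski, Expander graphs,
  gonality, and variation of Galois representations,
  \emph{Duke Math. J.} 161 (2012).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian
    varieties}, Springer, 1990.

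\bibitem{GR} \'E.~Gaudron and G.~R\'emond, Nouveaux th\'eor\`emes
  d'isog\'enie, \emph{M\'em. Soc. Math. France} 176 (2023).

\bibitem{SGA} A.~Grothendieck, \emph{Groupes de monodromie en
    g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288,
  Springer, 1972.

\bibitem{HP12} P.~Habegger and J.~Pila, Some unlikely intersections
  beyond Andr\'e--Oort, \emph{Compositio Math.} 148 (2012).

\bibitem{HP16} P.~Habegger and J.~Pila, O-minimality and certain
  atypical intersections, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49
  (2016).

\bibitem{Kuh} L.~K\"uhne, An effective result of Andr\'e--Oort type,
  \emph{Ann. of Math.} 176 (2012).

\bibitem{MW} D.~Masser and G.~W\"ustholz, Endomorphism estimates for
  abelian varieties, \emph{Math. Z.} 215 (1994).

\bibitem{MVW} C.~Matthews, L.~Vaserstein and B.~Weisfeiler, Congruence
  properties of Zariski-dense subgroups I,
  \emph{Proc. London Math. Soc.} 48 (1984).

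\bibitem{Nor} M.~Nori, On subgroups of $\GL_n(\F_p)$,
  \emph{Invent. Math.} 88 (1987).

\bibitem{OAI} OpenAI, Elliptic squares and Zilber--Pink for curves in
  $\cA_2$, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Orr} M.~Orr, Unlikely intersections with Hecke translates of a
  special subvariety, \emph{J. Eur. Math. Soc.} 23 (2021);
  arXiv:1710.04092.

\bibitem{Pap} G.~Papas, The Zilber--Pink conjecture for curves in
  $Y(1)^3$, arXiv:2611.39180.

\bibitem{Phi} P.~Philippon, Lemmes de z\'eros dans les groupes
  alg\'ebriques commutatifs, \emph{Bull. Soc. Math. France} 114 (1986);
  errata, 115 (1987).

\bibitem{PW} P.~Philippon and M.~Waldschmidt, Formes lin\'eaires de
  logarithmes sur les groupes alg\'ebriques commutatifs,
  \emph{Illinois J. Math.} 32 (1988).

\bibitem{Sil} J.~Silverman, Lower bounds for height functions,
  \emph{Duke Math. J.} 51 (1984).

\end{thebibliography}

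\end{document}
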